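\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\bPhi}{\overline{\Phi}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}

\title{The density of active particles in activated random walk on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

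\begin{document}
\maketitle

\begin{abstract}
We study activated random walk in continuous time, in any dimension and at any sleeping rate $0<\lambda<\infty$. We show that the density of active particles is governed by a single non-decreasing function $\Phi$ of the particle density, which vanishes below the critical density $\rho_c$ and is strictly positive above it. On $\Z^d$, for ergodic initial configurations of active particles under a moment condition, the odometer grows linearly in time with speed $\Phi(\rho)$ at every continuity point $\rho$ of $\Phi$. On a torus, or in a driven box with absorbing boundary, the density converges under diffusive scaling of space and time to the solution of the degenerate diffusion equation $\partial_t\rho=\Delta\Phi(\rho)+g$. The proof uses no information about the invariant measures of the active phase, which are unknown.
\end{abstract}

\section{Introduction and main results}

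Bak, Tang and Wiesenfeld \cite{BTW} proposed that a slowly driven system with dissipation at its boundary can bring itself to a critical point, and called this self-organised criticality (SOC). The usual explanation \cite{DMVZ,VDMZ} rests on an order parameter, the density of active particles. This should be a function of the particle density that is zero below a critical value and positive above it. Mass then piles up where the density is subcritical, and is carried to the boundary by a nonlinear diffusion where it is supercritical. The description of SOC by a singular diffusion equation goes back to Carlson, Chayes, Grannan and Swindle \cite{CCGS}.

Activated random walk (ARW) is the model in which one hopes to prove such statements \cite{DRS,Rolla,LS}. Active particles perform simple random walks with jump rate one. An active particle that is alone at its site falls asleep at rate $\lambda$, and then stays put until another particle arrives. On $\Z^d$ there is a critical density $\rho_c=\rho_c(d,\lambda)$, which lies in $(0,1)$; see \cite{Rolla,AFG}. Rolla, Sidoravicius and Zindy \cite{RSZ} proved that it is universal. An ergodic configuration of active particles almost surely fixates if its density is below $\rho_c$, and almost surely stays active if its density is above $\rho_c$.

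Most research on ARW exploits the Abelian property, and so concerns the configuration left after all activity has ended. In dimension one this has led to a detailed picture of the stationary state of the driven-dissipative chain, including the fact that its density tends to $\rho_c$ \cite{HJJ,Forien,HJJM,JJM}. Mean-field versions are treated in \cite{JMT,JKM,RRS}. The Abelian property, however, discards time. Above $\rho_c$ every site is visited infinitely often, but this does not say that the density of active particles has a limit, or even that it stays away from zero. For the related problem of interfaces in random media, the possibility of an intermediate phase with zero speed is discussed by Bodineau and Teixeira \cite{BT}.

The evolution itself is understood on the complete graph. J\'arai, M\"onch and Taggi \cite{JMT} showed that, during stabilisation, the fraction of active particles follows the function $(1+\lambda)\rho-\lambda$ of the current density $\rho$, and they located the critical density as the zero of this function. On lattices, degenerate diffusion equations have been derived for internal diffusion limited aggregation \cite{GQ}, which is essentially the case $\lambda=\infty$, and for the facilitated exclusion process on $\Z$ \cite{BESS,BES}. These models have explicit invariant measures and explicit critical densities. For the conserved lattice gas on $\Z^2$, which like ARW has neither, the hydrodynamic behaviour has been studied numerically \cite{ERSS}.

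In this paper we construct the lattice counterpart of the function found in \cite{JMT}, show that its threshold is $\rho_c$, and prove that it determines the macroscopic time evolution. To our knowledge these results are new in every dimension, including $d=1$.

We now fix the notation. Let $d\ge1$ and $\lambda\in(0,\infty)$. We write $n_t(x)$ for the number of particles at $x$ at time $t$, and $A_t(x)$ for the number of active ones. Thus $S_t=n_t-A_t$ takes values in $\{0,1\}$. The \emph{odometer} is
\[
u_t(x)=\int_0^tA_s(x)\,ds .
\]
All particles are active at time zero. For a non-decreasing function $\Phi:[0,\infty)\to[0,\infty)$ we fill in the jumps by setting $\bPhi(r)=[\Phi(r-),\Phi(r+)]$, where $\Phi(0-)=0$.

\begin{theorem}[The order parameter]\label{thm:order}
There is a non-decreasing function $\Phi$, depending only on $d$ and $\lambda$ and satisfying $(r-1)_+\le\Phi(r)\le r$, with the following properties.
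\begin{enumerate}
\item[(i)] $\Phi(r)=0$ for $r<\rho_c$, and $\Phi(r)>0$ for $r>\rho_c$.
\item[(ii)] Consider ARW on $\Z^d$, where $n_0$ is translation invariant and ergodic, has density $r$, and satisfies $\E[n_0(0)^{2d}]<\infty$. Then
\[
\operatorname{dist}\Big(\frac1t\int_0^tA_s(0)\,ds,\ \bPhi(r)\Big)\longrightarrow0\quad\text{in probability as }t\to\infty .
\]
\end{enumerate}
\end{theorem}

So the long-run density of active particles exists, and depends on the initial law only through $r$, for all but at most countably many $r$. It is bounded away from zero for every $r>\rho_c$.

Our second theorem concerns inhomogeneous systems. Let $V_N=\{1,\dots,N\}^d$ and $Q=(0,1)^d$. We regard these either as tori, or as boxes from which particles are removed when they step outside. Active particles are added at each site at rate $g/N^2$, where $g\ge0$. On $\R^d$ we use the normalisation $\Delta=\frac1{2d}\sum_i\partial_i^2$. We say that $\rho\ge0$ solves
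\begin{equation}\label{eq:pde}
\partial_t\rho=\Delta a+g,\qquad a\in\bPhi(\rho),
\end{equation}
with initial value $\rho_0$, if the inclusion holds almost everywhere and
\[
\rho=\rho_0+gt+\Delta W,\qquad a=\partial_tW .
\]
Here $W$ must vanish at $t=0$, be periodic (on the torus) or vanish on $\partial Q$ (in the box), and lie in $W^{2,1}_2(Q\times(0,\tau))$ for every $\tau$. As usual, $W^{2,1}_p$ consists of the functions with two space derivatives and one time derivative in $L^p$.

\begin{theorem}[Diffusive hydrodynamic limit]\label{thm:hydro}
Consider ARW on the torus or the box $V_N$. Suppose that the initial configurations satisfy $\sum_xn_0(x)^{2d}=O(N^d)$, and that $N^{-d}\sum_xn_0(x)\delta_{x/N}$ converges weakly to $\rho_0(x)\,dx$. Then \eqref{eq:pde}, with the function $\Phi$ of Theorem~\ref{thm:order}, has a unique solution $\rho$. For every $\tau<\infty$ and every continuous $f$, vanishing on $\partial Q$ in the case of the box,
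\[
\sup_{t\le\tau}\Big|N^{-d}\sum_{x\in V_N}f(x/N)\,n_{tN^2}(x)-\int_Qf\rho_t\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

The profile $\rho_0$ may have both subcritical and supercritical regions. The assumption that the particles start active cannot be dropped, since for $g=0$ a sleeping configuration never moves. Together, the two theorems confirm the mechanism described at the start.

\begin{corollary}[Self-organisation]\label{cor:soc}
In the box, for every $\rho_0$ as in Theorem~\ref{thm:hydro},
\[
\lim_{g\downarrow0}\ \limsup_{t\to\infty}\ \frac1t\int_0^t\!\!\int_Q|\rho_s-\rho_c|\,dx\,ds=0 .
\]
\end{corollary}

We do not prove that $\Phi$ is continuous. In particular, the prediction $\Phi(\rho_c+)=0$ of \cite{DRS,Rolla} remains open. Possible jumps of $\Phi$ do not affect the uniqueness of the limit in Theorem~\ref{thm:hydro}.

\section{The odometer as a monotone flow}\label{sec:flow}

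We use a continuous-time version of the site-wise representation \cite{Rolla}. It turns the odometer into an interface moving through a fixed random medium. This point of view is familiar in physics \cite{VDMZ}, where Lemma~\ref{lem:comp} below is known as Middleton's no-passing rule \cite{Mid}.

On the lattice, let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$ both on $\Z^d$ and on $\R^d$. Let $P_t=e^{t\Delta}$. For finite $\Lambda$, let $\partial\Lambda$ be its outer boundary, $\bar\Lambda=\Lambda\cup\partial\Lambda$, and $G_\Lambda$ the inverse of $-\Delta$ with zero boundary values. The norm $\|\cdot\|$ is the supremum norm. We use the standard heat kernel bounds, Harnack inequality and interior estimates for $\Delta$ without further comment. ``With high probability'' means with probability tending to one.

\textit{Marks and heights.} Each site $x$ carries independent Poisson processes of \emph{marks} on $(0,\infty)$. For each neighbour $y$ there are jump marks of rate $1/2d$, with counting function $J_{xy}$, and there are sleep marks of rate $\lambda$. For a \emph{height function} $h\ge0$, the net inflow at $x$ is
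\[
\cF h(x)=\sum_{y\sim x}\big(J_{yx}(h(y))-J_{xy}(h(x))\big).
\]
Let $\cZ h(x)=1$ if the last mark of $x$ in $(0,h(x)]$ is a sleep mark, and $\cZ h(x)=0$ otherwise. For an integer-valued $\eta$, which may be negative, set
\[
\cA(\eta,h)=(\eta+\cF h)_+-\one\{\eta+\cF h=\cZ h=1\}.
\]
Let $\eta_t$ count the initial particles together with those added up to time $t$. Then the solution of
\begin{equation}\label{eq:flow}
\frac{d}{dt}h_t=\cA(\eta_t,h_t)
\end{equation}
started from $h_0=0$ is the odometer $u_t$ of ARW, and $n_t=\eta_t+\cF u_t$. In a box, the heights outside are kept at zero. On $\Z^d$ the process exists for translation invariant initial laws of finite mean \cite{Rolla}, and the usual time change of counting processes represents it in the same way. We also use the equivalent description by labelled particles, each of which follows its own random walk while it is active.

\begin{lemma}[Comparison]\label{lem:comp}
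Let $\Lambda$ be finite. Let $h_t$ and $h_t'$ be continuous non-decreasing families of height functions on $\bar\Lambda$ that solve \eqref{eq:flow} in $\Lambda$, with the same marks and with $\eta_t\le\eta'_t$. If $h_0\le h'_0$, and $h_t\le h'_t$ on $\partial\Lambda$ for $t\le T$, then $h_t\le h'_t$ for $t\le T$.
\end{lemma}

\begin{proof}
Suppose the order holds up to a time $t<T$. All speeds in $\Lambda$ are constant on a short interval to the right of $t$. If $h_t(x)=h'_t(x)$, then $\cF h_t(x)\le\cF h'_t(x)$ and $\cZ h_t(x)=\cZ h'_t(x)$, so the speeds at $x$ are ordered. Hence the order persists beyond $t$.
\end{proof}

We call $h$ \emph{stable} for $\eta$ in $\Lambda$ if $\eta+\cF h\le\cZ h$ in $\Lambda$. Then $h$ is a constant solution of \eqref{eq:flow}, so it dominates the odometer of $\eta$ in the box $\Lambda$ at all times. This is the least action principle.

\textit{Explorations.} An \emph{exploration} is a continuous, non-decreasing, adapted family $h_t$ with $h_0=0$, such that the processes $J_{xy}(h_t(x))-h_t(x)/2d$ are local martingales without common jumps. The odometer is an exploration. So is any procedure that raises heights without looking at the marks above them. When such a procedure stops, the marks above the current heights are \emph{fresh}, that is, they are Poisson processes independent of the past. To \emph{force a jump} at $x$ means to raise $h(x)$ to its next jump mark, whatever the number of particles at $x$.

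\begin{lemma}[Noise]\label{lem:noise}
Let $\Lambda$ be a cube of side at most $L$, with $L$ large, and let $h_t$ be an exploration on $\bar\Lambda$. Put $e_t=G_\Lambda(\cF h_t-\Delta h_t)$. With probability at least $1-2L^de^{-L^{1/4}}$,
\[
\|e_t\|\le CL^{-1/4}\|h_t\|+L^{3/2}\quad\text{for all }t .
\]
\end{lemma}

\begin{proof}
Fix $z\in\Lambda$ and let $f=G_\Lambda(z,\cdot)$. Then
\[
e_t(z)=\sum_x\sum_{y\sim x}(f(y)-f(x))\big(J_{xy}(h_t(x))-h_t(x)/2d\big).
\]
We have $\|f\|\le CL$ and $\sum_x\sum_{y\sim x}(f(y)-f(x))^2=4d\,f(z)\le CL$. For $\theta=\pm L^{-5/4}$, the exponential martingale of $\theta e_t(z)$ is therefore at least $\exp(\theta e_t(z)-C\theta^2L\|h_t\|)$. It exceeds $e^{L^{1/4}}$ at some time with probability at most $e^{-L^{1/4}}$. Sum over $z$ and over the two signs.
\end{proof}

If $\cH h$ denotes the harmonic extension of the boundary values of $h$, then by the definition of $e$,
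\begin{equation}\label{eq:decomp}
\Delta(h-e)=\cF h\quad\text{and}\quad h=\cH h-G_\Lambda\cF h+e\qquad\text{in }\Lambda .
\end{equation}

The next lemma produces a prescribed configuration of active particles at a prescribed macroscopic height. It is close in spirit to the embedding of one configuration into another in \cite{RSZ}. Let $\xi:\Lambda\to\Z$, and let $\phi:\bar\Lambda\to\R$ satisfy $\Delta\phi=\xi$ in $\Lambda$. To \emph{plant $\xi$ with potential $\phi$}, start from zero heights, raise the heights on $\partial\Lambda$ to $\phi$, and then force jumps at sites $x\in\Lambda$ with $\cF h(x)>\xi(x)$ until there are none. This ends almost surely, since each excess particle walks until it finds a vacancy or leaves $\Lambda$.

\begin{lemma}[Planting]\label{lem:plant}
Let $\Lambda$ be a cube of side at most $L$, and suppose $L^{1.9}\le\phi\le L^{2.1}$. With high probability, uniformly in $\Lambda$, $\xi$ and $\phi$, the planted height function satisfies
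\[
\cF h=\xi\ \text{ and }\ \cZ h=0\ \text{ in }\Lambda,\qquad\|h-\phi\|\le CL^{1.85}.
\]
\end{lemma}

\begin{proof}
At the end $\cF h\le\xi$, with equality on $U=\{x\in\Lambda:h(x)>0\}$. By \eqref{eq:decomp}, the function $h-e-\phi$ is superharmonic in $\Lambda$ and harmonic in $U$. It vanishes on $\partial\Lambda$ and is at most $\|e\|$ on $\Lambda\setminus U$. The maximum principle gives $\|h-\phi\|\le2\|e\|$. By Lemma~\ref{lem:noise}, we get first $\|h\|\le2L^{2.1}$ and then $\|e\|\le CL^{1.85}$. Hence $h>0$ everywhere, so $U=\Lambda$. All heights in $\Lambda$ lie at jump marks, so $\cZ h=0$.
\end{proof}

When planting succeeds, the flow \eqref{eq:flow} started from $h$ equals $h$ plus the flow started from zero with the fresh marks and with $\xi$ added to $\eta_t$.

\paragraph{Outline of the paper.}
In Section~\ref{sec:main} we state three propositions, construct $\Phi$, and deduce the main results. The first proposition gives subsequential scaling limits, and is proved in Section~\ref{sec:compact}. The second says that activity is a monotone function of density across all limits taken along the same scales. It replaces the usual one-block and two-blocks estimates, and is proved in Section~\ref{sec:mono}. The third is a large deviation bound, needed only to show that $\Phi>0$ above $\rho_c$. It is proved in Section~\ref{sec:ld}.

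\section{Proof of the main results from three propositions}\label{sec:main}

We need one auxiliary process. The \emph{$T$-woken system} is ARW on the torus of side $M$ with $\lfloor rM^d\rfloor$ particles, in which all particles are woken at the times $0,T,2T,\dots$. The configurations $(n_{kT})_{k\ge0}$ form an irreducible finite Markov chain. Its stationary law is unique, and hence invariant under the symmetries of the torus.

Let $L\to\infty$ along a sequence, and let $T=T_L$ satisfy $T/L^2\to\tau\in(0,\infty)$. We observe one of the following systems in $V_L$ during $[0,T]$:
\begin{enumerate}
\item[(a)] the torus or box of Theorem~\ref{thm:hydro}, with $N=L$;
\item[(b)] the system on $\Z^d$ of Theorem~\ref{thm:order}(ii), with $g=0$;
\item[(c)] the stationary $T$-woken system, with $r$ fixed, $M=M_L\ge L$ and $g=0$.
\end{enumerate}
Write $\langle\chi,f\rangle_L=L^{-d}\sum_x\chi(x/L)f(x)$.

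\begin{proposition}[Compactness]\label{prop:compact}
In each case there are a subsequence and a random continuous function $\Psi$ on $Q\times(0,\tau)$, locally in $W^{2,1}_p$ for all $p<\infty$, such that for all $\chi\in C_c^\infty(Q)$
\[
L^{-2}(u_{tL^2}-u_{sL^2})(\lceil Lx\rceil)\to\Psi(x,t)-\Psi(x,s),\qquad
\langle\chi,n_{tL^2}\rangle_L\to\int_Q\big(gt\chi+\Psi(\cdot,t)\Delta\chi\big).
\]
The convergence is joint in law, and locally uniform in $x\in Q$ and $s,t\in(0,\tau)$.
\end{proposition}

We call $(\rho,a)=(gt+\Delta\Psi,\partial_t\Psi)$ a \emph{limit}. Both functions are non-negative. The \emph{range} of the limit is the support of the law of $(\rho,a)(x,t)$, where $(x,t)$ is uniform in $Q\times(0,\tau)$ and independent of $\Psi$. We write $\bE$ for the expectation under this law.

\begin{proposition}[Monotonicity]\label{prop:mono}
Consider two limits along the same sequence of scales $L$, possibly of different systems. If $(r,v)$ lies in the range of the first and $(r',v')$ in the range of the second, then $(r-r')(v-v')\ge0$.
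\end{proposition}

\begin{proposition}[Supercritical stable states]\label{prop:ld}
Let $X_N$ be the number of particles that remain in the box $V_N$ after stabilising one active particle per site. For every $\eps>0$ there is $c>0$ such that, for all large $N$,
\[
\P\big[X_N\ge(\rho_c+\eps)N^d\big]\le e^{-cN^d}.
\]
\end{proposition}

For $d=1$, Proposition~\ref{prop:ld} is due to Hoffman, Johnson and Junge \cite{HJJ}.

\subsection{Construction of $\Phi$}

Let $v(r,T,M)=\E u_T(0)/T$ in the stationary $T$-woken system. By the ergodic theorem, this is the almost sure limit of $u_t(0)/t$ from any initial configuration. Waking all particles amounts to erasing the sleep marks below the current heights. The proof of Lemma~\ref{lem:comp} still applies if the upper solution is woken whenever the lower one is, because then $\cZ h'(x)\le\cZ h(x)$ where the two touch. Therefore $v$ is non-decreasing in $r$, and $v(r,2T,M)\le v(r,T,M)$. We define
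\begin{equation}\label{eq:Phi}
\Phi(r)=\lim_{j\to\infty}\ \liminf_{M\to\infty}\ v(r,2^j,M).
\end{equation}
This function is non-decreasing, and $(r-1)_+\le\Phi(r)\le r$ since $0\le S_t\le1$. The monotonicity in $T$ is what makes $\Phi$ independent of the sequence of scales.

\begin{lemma}\label{lem:cov}
Consider a limit in case (b) or (c) with density $r$, and suppose that $\E u_T(0)/T\to v$. Then $\bE\rho=r$, $\bE a=v$ and $\bE[\rho a]\le rv$.
\end{lemma}

\begin{proof}
Let $\gamma_t(z)=\E[A_t(0)(n_t(z)-\one\{z=0\})]$. The displacement between two distinct particles is a random walk whose jump rate is the number of active particles in the pair. Hence
\begin{equation}\label{eq:pair}
\frac d{dt}\E[n_t(0)n_t(z)]=\Delta\gamma_t(z)+\Delta\gamma_t(-z).
\end{equation}
Let $\chi\in C_c^\infty(Q)$ be a probability density, and put $Y_t=\Cov(\langle\chi,A_t\rangle_L,\langle\chi,n_t\rangle_L)$. We claim that
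\begin{equation}\label{eq:cov}
\limsup_{L\to\infty}\frac1T\int_0^TY_t\,dt\le0 .
\end{equation}

In case (c), integrate \eqref{eq:pair} over a period. The time average of $\gamma_t$ is even, so it is harmonic on the torus and hence constant. With $K$ particles, summing over $z$ shows that the constant is $v(r,T,M)(K-1)/M^d$. So the time average of $\Cov(A_t(0),n_t(z))$ is at most $r\one\{z=0\}$, which gives \eqref{eq:cov}.

In case (b), let $\chi_L(z)=L^{-d}\chi(z/L)$, and let $m$ be the convolution of $\chi_L$ with its reflection. Fix $\eps\in(0,1)$, put $\mu=\eps/L^2$ and $k=(\mu-\Delta)^{-1}m$, and define
\[
\cV_t=\sum_zk(z)\,\Cov(n_t(0),n_t(z)).
\]
The kernel $k$ is non-negative and positive definite, with sum at most $C/\mu$. Use \eqref{eq:pair} and $\Delta k=\mu k-m$. In the term with $\mu k$, write $A=n-S$ and apply the Cauchy--Schwarz inequality. This gives
\[
\frac d{dt}\cV_t\le-2Y_t+2\mu\cV_t+C\sqrt{\mu\cV_t}+CL^{-d}.
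\]
By the mean ergodic theorem, $\cV_0\le\mu^{-1}\Var\langle\chi,n_0\rangle_L=o(L^2)$. Also $Y_t\ge-1$, because $0\le S_t\le1$. Gronwall's lemma gives $\cV_t\le CL^2$ for $t\le T$. Since $\cV_T\ge0$, the left side of \eqref{eq:cov} is at most $C\sqrt\eps$, and the claim follows.

By \eqref{eq:cov} and $0\le n-A\le1$, the functions $\langle\chi,n_t\rangle_L$ and $\langle\chi,A_t\rangle_L$ are bounded in $L^2(d\P\,dt/T)$. So their means pass to the limit, which gives $\bE\rho=r$ and $\bE a=v$. By Proposition~\ref{prop:compact}, the first function converges locally uniformly in rescaled time, and the second converges vaguely as a measure in time. Fatou's lemma and \eqref{eq:cov} give
\[
\frac1\tau\,\E\int_0^\tau\Big(\int\chi\rho_t\Big)\Big(\int\chi a_t\Big)dt\le rv .
\]
Let $\chi$ shrink to a point $x$ and apply Fatou's lemma again, for almost every $x$.
\end{proof}

The next proof is a version of Minty's monotonicity argument \cite{Minty}.

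\begin{lemma}[Local equilibrium]\label{lem:loceq}
Every limit almost surely satisfies $a\in\bPhi(\rho)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $(r_1,v_1)$ lie in the range of the limit, and fix $r>0$. For each $L$ in the sequence, let $T$ be the power of two in $[L^2,2L^2)$. By \eqref{eq:Phi} we can choose $M\ge L$ such that $v(r,T,M)\to\Phi(r)$. Along a subsequence these woken systems have a limit $(\rho',a')$. By Proposition~\ref{prop:mono} and Lemma~\ref{lem:cov},
\[
0\le\bE\big[(\rho'-r_1)(a'-v_1)\big]\le(r-r_1)(\Phi(r)-v_1).
\]
Letting $r$ tend to $r_1$ from either side gives $v_1\in\bPhi(r_1)$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:order} and~\ref{thm:hydro}}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
If $W$ and $W'$ correspond to two solutions, the monotonicity of $\bPhi$ gives
\[
0\le\int_0^t\!\!\int_Q\partial_s(W-W')\,\Delta(W-W')=-\frac1{4d}\int_Q|\nabla(W-W')(\cdot,t)|^2 .
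\]
So $\nabla W$ and $\rho$ are unique. In the box, $W$ itself is unique.

Let $f$ be a trigonometric eigenfunction on $Q$ with the relevant boundary condition and $\Delta f=-\mu f$. Its discrete counterpart is an eigenfunction of the random walk on $V_N$. Hence, uniformly in $t\le\tau$ and in probability,
\begin{equation}\label{eq:weak}
\langle f,n_{tN^2}\rangle_N=\int f(\rho_0+gt)-\mu\int_0^t\langle f,A_{sN^2}\rangle_N\,ds+o(1),
\end{equation}
since the martingale term has variance $O(N^{-d})$. The rescaled space-time measures of $n$ and $A$ have tight total masses. Consider a subsequence along which they converge in law, jointly with the convergence in Proposition~\ref{prop:compact}, to measures $\rho$ and $a$. Then $\sigma=\rho-a$ has a density with values in $[0,1]$.

By \eqref{eq:weak}, the function $W_f(t)=\int_0^t\int fa$ satisfies $W_f'=\int f(\rho_0+gt-\sigma_t)-\mu W_f$. The moment assumption gives $\rho_0\in L^2$. So the $W_f$ are the Fourier coefficients of the solution $W\in W^{2,1}_2$ of
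\[
\partial_tW-\Delta W=\rho_0+gt-\sigma,\qquad W(\cdot,0)=0 .
\]
The eigenfunctions span a dense subspace of the admissible test functions, so $a=\partial_tW$ and $\rho=\rho_0+gt+\Delta W$ in $Q$. By Lemma~\ref{lem:loceq}, $\rho$ solves \eqref{eq:pde}. This proves existence. Uniqueness and \eqref{eq:weak} give the stated convergence for eigenfunctions, and the general case follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
(ii) Let $T\to\infty$ and $L=\lceil\sqrt T\rceil$. Take a limit in case (b) along which $\E u_T(0)/T$ converges. The product $(\rho-r)(a-\Phi(r))$ is non-negative by Lemma~\ref{lem:loceq}, and has non-positive mean by Lemma~\ref{lem:cov}. So almost everywhere $\rho=r$ or $a=\Phi(r)$, and in either case $a\in\bPhi(r)$. By continuity, $\Psi(x,1-\eps)-\Psi(x,\eps)\in(1-2\eps)\bPhi(r)$ for every $x$. The two omitted time intervals contribute at most $2r\eps+o(1)$ to the mean of $u_T/T$. Translation invariance gives the claim.

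(i) For $r<\rho_c$, a Poisson configuration of density $r$ fixates, so $u_t(0)$ stays bounded. By (ii), $\Phi(r-)=0$. Hence $\Phi=0$ on $[0,\rho_c)$.

Suppose that $\Phi(r)=0$ for some $r>\rho_c$. Then $r\le1$. Apply Theorem~\ref{thm:hydro} in the box, with $g=0$, $n_0\le1$ and $\rho_0=r$. The solution is $W=0$, so $\rho=r$ and $a=0$. Fix a small $\beta>0$. With high probability there is a time $t$ at which at least $(r-\beta)N^d$ particles sleep, and hence at most $2\beta N^d$ are active. The height function $u_t$ is stable for $n_0-A_t$.

For an integer-valued $\eta\le1$ with final odometer $u^\eta$, let $X(\eta)=\sum_{V_N}(\eta+\cF u^\eta)$. The sum $\sum_{V_N}\cF h$ is minus the number of exits, so it decreases in $h$. By the least action principle, $X(n_0-A_t)\ge(r-\beta)N^d$.

For deterministic $\eta\le1$, the variable $X(\eta)$ is stochastically smaller than $X_N$. To see this, we remove particles by forcing, as in \cite{LL}. Start with one particle per site, force $1-\eta(x)$ walks from each $x$ until they leave the box, and then stabilise $\eta$ with the fresh marks. The resulting heights are stable, and the least action principle applies again.

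There are at most $\exp(C\beta\log(1/\beta)N^d)$ possible values of $A_t$. For small $\beta$, a union bound over them contradicts Proposition~\ref{prop:ld}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soc}]
Let $G$ be the Green operator of $Q$ and $\varphi=G1$, which is bounded and positive. The non-negative quantity $\frac12\int(\rho-\rho_c)G(\rho-\rho_c)$ has time derivative $\int(g\varphi-a)(\rho-\rho_c)$. Write $[\,\cdot\,]$ for the average over $Q\times(0,t)$. As $t\to\infty$,
\[
\Phi(\rho_c+\eps)\,[(\rho-\rho_c-\eps)_+]\le[a(\rho-\rho_c)]\le g\,[\varphi(\rho-\rho_c)]+o(1),
\]
where we used that $a=0$ when $\rho<\rho_c$. Since $\Phi(\rho_c+\eps)>0$, for small $g$ this gives $[(\rho-\rho_c)_+]\le2\eps+o(1)$. Since the left side is non-negative, it also gives $[\varphi(\rho_c-\rho)_+]\le C\eps+o(1)$. As $(\rho_c-\rho)_+$ is bounded and $\eps$ is arbitrary, the claim follows.
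\end{proof}

\section{Proof of Proposition~\ref{prop:compact}}\label{sec:compact}

\subsection{A priori bounds}

Let $\Gamma=\int_0^TP_t\,dt$ for the walk on the underlying graph. Since $\Gamma(x,y)\le CL$, we can fix $\theta=c/L$ with $\theta\Gamma(x,y)\le1/2$. Let $\Lambda=\{2,\dots,L-1\}^d$.

\begin{lemma}\label{lem:apriori}
In cases (a)--(c), the variables $L^{-2}\|G_\Lambda n_0\|$ and $L^{-2}\max_{V_L}u_T$ are tight.
\end{lemma}

\begin{proof}
We first show that $L^{-2}\max_{V_L}\Gamma n_0$ is tight. In cases (a) and (b), the bound $P_t(x,y)\le C(1+t)^{-d/2}e^{-|x-y|/L}$ for $t\le T$ and Jensen's inequality give
\[
\max_{V_L}P_tn_0\le C(1+t)^{-1/4}\Big(\sum_ye^{-|y|/L}n_0(y)^{2d}\Big)^{1/(2d)}.
\]
The last factor has mean $O(L^{1/2})$, and we integrate over $t$.

In case (c), fix $x$ and let $f=\Gamma(x,\cdot)$, so that $\Delta f\ge-\delta_x$. Put $k_s=1+\theta P_{T-s}f$ and $Z_s=\prod_yk_s(y)^{n_s(y)}$. The drift of $Z_s$ is
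\[
-Z_s\sum_yS_s(y)\frac{\Delta k_s(y)}{k_s(y)}\le\theta Z_s .
\]
Also $Z_0\le\exp(\theta P_T\Gamma n_0(x))$ and $Z_T\ge\exp(\theta\Gamma n_T(x)/2)$. So $\Gamma n_T(x)\le2P_T\Gamma n_0(x)+4T$, except with probability $e^{-\theta T}\le e^{-cL}$. The heat kernel bound gives $\sum_y\max_{x\in V_L}P_T\Gamma(x,y)\le CL^2$, so $\max_{V_L}P_T\Gamma n_0$ has mean $O(L^2)$. Since $n_T$ and $n_0$ have the same law, tightness follows.

A walk leaves $\Lambda$ within time $T$ with probability bounded away from zero. Hence $\|G_\Lambda n_0\|\le C\max_{V_L}\Gamma n_0$. Next, $u_T(x)$ is at most the sum of the local times at $x$ of independent walks of duration $T$, one for each initial or added particle. By Kac's moment formula, the local time $l$ of a walk from $y$ satisfies $\E e^{\theta l}\le1+2\theta\Gamma(y,x)$. Therefore $u_T(x)\le2\Gamma n_0(x)+CL^2$, except with probability $e^{-cL}$.
\end{proof}

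\subsection{Convergence of the heights}\label{ssec:heights}

Given $n_0$, use auxiliary marks to plant $n_0$ in $\Lambda$ with potential $L^2+\|G_\Lambda n_0\|-G_\Lambda n_0$. By Lemmas~\ref{lem:plant} and \ref{lem:apriori}, this succeeds with high probability. Let $h^0$ be the planted height function, and place the marks of our system above $h^0$. The combined marks are again independent Poisson processes. They are independent of the numbers $\pi_t(x)$ of added particles. From now on $\cF$ and $\cZ$ refer to the combined marks. When planting succeeds, $H_t=h^0+u_t$ satisfies
\begin{equation}\label{eq:H}
\frac d{dt}H_t=\cA(\pi_t,H_t),\qquad n_t=\pi_t+\cF H_t\qquad\text{in }\Lambda .
\end{equation}
Define $\Psi^L(x/L,t)=L^{-2}H_{tL^2}(x)$, and interpolate multilinearly in space. We show that $\Psi^L$ converges in law along a subsequence, locally uniformly.

We have $\sum_yG_\Lambda(z,y)^2\le CL^3$. The exponential martingale with parameter $\pm L^{-3/2}$ then shows, as in Lemma~\ref{lem:noise}, that with high probability
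\begin{equation}\label{eq:pi}
\sup_{t\le T}\|G_\Lambda(\pi_t-gt/L^2)\|\le CL^{7/4}.
\end{equation}
Let $\tilde e_t$ be the sum of this term and the error $e_t$ of Lemma~\ref{lem:noise} for $H_t$, extended by zero to $\Z^d$. Then $L^{-7/4}\sup_t\|\tilde e_t\|$ is tight, and
\begin{equation}\label{eq:npot}
n_t=gt/L^2+\Delta(H_t-\tilde e_t)\qquad\text{in }\Lambda .
\end{equation}
Let $z_t=\int_0^t\Delta P_{t-s}\tilde e_s\,ds$ on $\Z^d$. The operator $\Delta P_t$ has norm at most $C/(1+t)$ on $\ell^\infty$. So $\|z_t\|\le C\log L\,\sup_s\|\tilde e_s\|$, which is $o(L^2)$ in probability. Since $\frac d{dt}H_t=n_t-S_t$,
\[
(\partial_t-\Delta)(H+z)=gt/L^2-S_t\qquad\text{in }\Lambda .
\]
The right side is bounded, and $L^{-2}\|H_T\|$ is tight. The interior H\"older estimate for the discrete heat equation shows that $\Psi^L$ is tight for locally uniform convergence. Any limit $\Psi$ satisfies $\Psi\ge1$, and $(\partial_t-\Delta)\Psi$ is bounded. Hence $\Psi$ is locally in $W^{2,1}_p$ for all $p<\infty$. The convergence of $\langle\chi,n_{tL^2}\rangle_L$ follows from \eqref{eq:npot} by summation by parts. \qed

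\section{Proof of Proposition~\ref{prop:mono}}\label{sec:mono}

Near almost every point, $\Psi$ is close to a polynomial. We use this to extract a local problem, as in Pegden and Smart's analysis of the Abelian sandpile \cite{PS}, and then argue by comparison, as in the homogenisation of fully nonlinear equations \cite{CSW}. The difficulty here is that $H$ chooses its own position among the marks, so the marks that it sees need not be typical. We show that it has too few macroscopically distinct positions to exploit this freedom.

We use two facts from analysis, with $p=d+2$.
\begin{enumerate}
\item[(F1)] A function that is locally in $W^{2,1}_p$ has, at almost every point $(x,t)$, a Taylor expansion of order two in space and one in time. The error at $(y,s)$ is $o(|y-x|^2+|s-t|)$, and the coefficients are the weak derivatives \cite{CFKS}.
\item[(F2)] For a cube $D\subset\R^d$, the unit ball of $W^{2,p}(D)$ can be covered by $\exp(C_D\,\eps^{-d/2})$ balls of radius $\eps$ in the supremum norm \cite{BS}.
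\end{enumerate}

\subsection{The cell problem}

For $r\ge0$ let $\xi_r(x)=\lfloor r(x_1+1)\rfloor-\lfloor rx_1\rfloor$. The partial sums of $\xi_r-r$ in the first coordinate are bounded, so
\begin{equation}\label{eq:xi}
\|G_{V_\ell}(\xi_r-r)\|\le C\ell .
\end{equation}
Let $w^{\ell,r,v}$ be the solution of \eqref{eq:flow} in $V_\ell$ with $\eta=\xi_r$, $w_0=0$, and $w_t=vt$ on $\partial V_\ell$. We call it \emph{$\delta$-slow} if $w_t\le vt+\delta\ell^2$ on $V_\ell$ for all $t\le\ell^2$. We call it \emph{$\delta$-fast} if $w_t\ge vt-\delta\ell^2$ on $V_\ell$ for all $t\le\ell^2$.

\begin{lemma}\label{lem:cell}
Suppose that $\Psi^L\to\Psi$ in law, and let $(r,v)$ lie in the range of the limit. Let $\delta,\gamma\in(0,1)$. If $\beta$ is a sufficiently small power of two and $\ell=\lfloor\beta L/2\rfloor$, then for all large $L$ in the sequence,
\[
\P[w^{\ell,r,v}\text{ is $\delta$-slow}]\ge1-\gamma,\qquad\P[w^{\ell,r,v}\text{ is $\delta$-fast}]\ge1-\gamma .
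\]
\end{lemma}

\begin{proof}
\textit{Step 1: most small cubes are flat.} Put $\eps=\delta/40$. Let $E_t$ be the set of $x$ such that (F1) holds for $\Psi$ at $(x,t)$ and $|\rho-r|+|a-v|<\eps/2d$ there. By Fubini's theorem and the Lebesgue density theorem, there are a deterministic time $t$ and a deterministic closed dyadic cube $D\subset Q$ such that, with positive probability,
\begin{equation}\label{eq:dense}
\Psi(\cdot,t)\in W^{2,p}(D)\quad\text{and}\quad|E_t\cap D|>(1-\gamma/2)|D| .
\end{equation}
Divide $D$ into $m=|D|\beta^{-d}$ cubes of side $\beta$. Call such a cube $B$ \emph{flat} if there is a quadratic polynomial $q$ with $\Delta q=r-gt$ and
\[
|\Psi(x,t+s)-q(x)-vs|<\eps\beta^2\qquad\text{for }x\in B,\ 0\le s\le\beta^2 .
\]
For each $x\in E_t\cap D$, the cube containing $x$ is flat once $\beta$ is small. So on the event \eqref{eq:dense}, at least $(1-\gamma/2)m$ cubes are flat for all small $\beta$.

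\textit{Step 2: there are few positions.} Let $\kappa>0$. Since $W^{2,p}(D)$ is separable, it contains a deterministic ball of radius $\kappa$ such that, with positive probability, \eqref{eq:dense} holds and $\Psi(\cdot,t)$ lies in this ball. By (F2), the ball has an $\eps\beta^2$-net $\mathcal N$ in the supremum norm with
\[
\log|\mathcal N|\le C_D\big(\kappa/\eps\beta^2\big)^{d/2}\le\gamma^2m/4,
\]
provided that $\kappa$ is small. This choice of $\kappa$ does not depend on $\beta$. As $\Psi\ge1$, we may discard the elements of $\mathcal N$ that are not at least $1/2$.

Thus there is $p_0>0$ such that, for every small $\beta$, the following holds with probability more than $p_0$:
\begin{equation}\label{eq:event}
\text{at least $(1-\gamma/2)m$ cubes are flat, and }\max_D|\Psi(\cdot,t)-f|<\eps\beta^2\text{ for some }f\in\mathcal N .
\end{equation}
This is an open condition on $\Psi$. So for large $L$ it also holds for $\Psi^L$ with probability at least $p_0$.

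\textit{Step 3: independent tests.} In the interior of each cube $LB$ choose a translate $B_L$ of $V_\ell$, together with its boundary. For $f\in\mathcal N$, use the marks of \eqref{eq:H} to plant $\xi_r-\pi_{tL^2}$ in $B_L$, where $\xi_r$ is translated accordingly. Take the potential with boundary values $L^2(f(\cdot/L)-4\eps\beta^2)$. Let $h^{f,B}$ be the planted height function, and let $w^{f,B}$ solve the cell problem with the marks above it.

For fixed $f$, the $m$ processes $w^{f,B}$ are independent copies of $w^{\ell,r,v}$, since they use fresh marks at disjoint sets of sites. The number of pairs $(f,B)$ does not depend on $L$. By Lemma~\ref{lem:plant}, \eqref{eq:pi} and \eqref{eq:xi}, all the plantings succeed with high probability. In that case $h^{f,B}+w^{f,B}$ solves \eqref{eq:flow} in $B_L$ with the constant configuration $\eta=\pi_{tL^2}$.

Suppose that \eqref{eq:event} holds for $\Psi^L$ with the function $f$, and that $B$ is flat with polynomial $q$. Then $|f-q|<2\eps\beta^2$ on $B$. The function $L^2q(\cdot/L)$ has discrete Laplacian $r-gt$. By the maximum principle, \eqref{eq:pi} and \eqref{eq:xi},
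\[
-6\eps\beta^2-o(1)\le L^{-2}h^{f,B}-q(\cdot/L)\le-2\eps\beta^2+o(1)\qquad\text{on }\bar B_L .
\]
So $h^{f,B}+w^{f,B}_s$ lies below $H_{tL^2+s}$ at $s=0$, and on $\partial B_L$ for all $s\le\beta^2L^2$. By Lemma~\ref{lem:comp} it does so throughout $B_L$. Flatness now gives $w^{f,B}_s\le vs+8\eps\beta^2L^2$, so $w^{f,B}$ is $\delta$-slow.

Hence, with probability at least $p_0-o(1)$, there is $f\in\mathcal N$ for which at least $(1-\gamma/2)m$ of the $w^{f,B}$ are $\delta$-slow. Suppose the first assertion of the lemma failed for infinitely many $L$. Hoeffding's inequality would give
\[
p_0\le|\mathcal N|\,e^{-\gamma^2m/2}\le e^{-\gamma^2m/4},
\]
which is false for small $\beta$.

For the second assertion, plant $\xi_r-\pi_{(t+\beta^2)L^2}$ with boundary values $L^2(f(\cdot/L)+4\eps\beta^2)$, and compare from above. The later time changes the potential by $O(g\beta^4L^2)$, which is negligible against $\eps\beta^2L^2$.
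\end{proof}

\subsection{Comparison of two cell problems}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
After passing to a subsequence, we may assume that both limits arise as in Section~\ref{ssec:heights}. Suppose that $r<r'$ and $v>v'$. Let $\delta>0$. Apply Lemma~\ref{lem:cell} to both limits with the same $\beta$. We find arbitrarily large $\ell$ for which $w^{\ell,r,v}$ is $\delta$-fast and $w^{\ell,r',v'}$ is $\delta$-slow, each with probability at least $2/3$.

Let $x_0$ be a central site of $V_\ell$. Using one and the same collection of marks, plant $\xi_r$ and $\xi_{r'}$ with the boundary values of
\[
q(x)=\ell^2+r|x-x_0|^2\qquad\text{and}\qquad q'(x)=(1+\delta)\ell^2+r'|x-x_0|^2,
\]
respectively. Let $h$ and $h'$ be the planted heights, and $w$ and $w'$ the cell solutions above them. With probability at least $1/3-o(1)$, both plantings succeed, $w$ is $\delta$-fast and $w'$ is $\delta$-slow.

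On this event $h=q+o(\ell^2)$ and $h'=q'+o(\ell^2)$ by \eqref{eq:xi}, so $h\le h'$. On $\partial V_\ell$ we have $q'-q\ge(r'-r)\ell^2/4$. So the boundary values of $h+w$ and $h'+w'$ stay ordered up to time $\theta\ell^2$, where $\theta=\min\{1,(r'-r)/4v\}$. Lemma~\ref{lem:comp}, evaluated at $x_0$ at this time, gives $(v-v')\theta\le3\delta+o(1)$. This is false for small $\delta$.
\end{proof}

\section{Proof of Proposition~\ref{prop:ld}}\label{sec:ld}

\subsection{Outline of the proof}

We first show that a density which stabilises in a cube of side $\ell$ with odometer $o(\ell^2)$ cannot exceed $\rho_c$. This finite-size criterion plays the role of the barrier construction for pinned interfaces in \cite{DDS}. Combined with the argument of Section~\ref{sec:mono}, it shows that a large cube is unlikely to become stable at a supercritical density while its heights advance by a bounded macroscopic amount.

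We then apply this to the last stage of each cube in the stabilisation of $V_N$. The beginning of the last stage is not a stopping time. A union bound over all its possible values, like the one over inflows in \cite{JJM}, would cost a power of $N$ for each cube. We show that these times can be encoded at a bounded cost per cube.

\subsection{A criterion for fixation}

\begin{lemma}\label{lem:fix}
Let $0<r\le1$. Suppose that for every $\delta>0$ there are arbitrarily large $\ell$ with $\P[\|w^{\ell,r,0}_\infty\|\le\delta\ell^2]\ge1-\delta$. Then $r\le\rho_c$.
\end{lemma}

\begin{proof}
The expected number of jumps in the stabilisation of $\xi_r$ in $V_\ell$ is $\E\sum_xw_\infty(x)$. The sum is at most the total exit time of $\ell^d$ walks, which has $L^2$ norm $O(\ell^{d+2})$. Therefore, for every $\delta>0$ there are arbitrarily large $\ell$ such that
\begin{equation}\label{eq:cheap}
\text{stabilising any active $\eta\le\xi_r$ in $V_\ell$ takes at most $\delta\ell^{d+2}$ jumps on average.}
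\end{equation}
We fix a small $\eps>0$, then $\delta$, and then such an $\ell$. Put $\ell'=\lfloor\eps\ell\rfloor$.

\textit{Geometry.} Tile $\Z^d$ by cubes of side $\ell+6\ell'$. Place a copy $B_i$ of $V_\ell$ at the centre of each tile, and let $\Sigma_i=\partial B_i$. The sites outside all the $\bar B_i$ form the \emph{corridor}. An \emph{approach} to $\Sigma_i$ begins when a particle coming from graph distance $2\ell'$ from $\Sigma_i$ reaches distance $\ell'$, on either side. It ends when the particle hits $\Sigma_i$ or returns to distance $2\ell'$.

Let $\nu(y)$ be the maximum over starting points of the probability that an approach ends at $y\in\Sigma_i$. Cover the starting points by $C_\eps$ balls of radius $c\ell'$ and apply the Harnack inequality in each. This gives $\sum_{y\in\Sigma_i}\nu(y)\le C_\eps$. So there is $\mu=\mu(\eps)>0$ such that, for large $\ell$,
\[
D(y)=\big\lceil6\mu\ell^d\nu(y)+\sqrt\ell\,\big\rceil\qquad\text{satisfies}\qquad\sum_{y\in\Sigma_i}D(y)\le\eps\ell^d .
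\]
Among $\mu\ell^d$ successive approaches, more than $D(y)$ end at $y$ with probability at most $2^{-\sqrt\ell}$, by the Chernoff bound. So the probability that this happens for some $y$ is at most $1/2$.

Define a periodic capacity $b$. It equals the copy of $\xi_r$ at the sites of $B_i$ at distance more than $2\ell'$ from $\Sigma_i$, it equals $-D$ on $\Sigma_i$, and it is zero elsewhere. Its mean $\bar b$ is at least $r-C\eps$. Choose a periodic configuration $0\le\eta\le b_+$ of density $\bar b-\kappa$, with $\kappa\in[\eps,2\eps]$.

\textit{The procedure.} Let $V$ be a large box made of tiles, and start from $\eta$. We write $n$ for the current particle counts, which may be negative on the $\Sigma_i$. A \emph{service} of tile $i$ has two parts.
\begin{enumerate}
\item[(1)] Force jumps at sites of $\bar B_i$ or of the corridor where $n>b$, until there are none.
\item[(2)] Treat all particles in $B_i$ as active, and stabilise $B_i$ with the fresh marks. Particles that reach $\Sigma_i$ stay there.
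\end{enumerate}
Serve every tile once. After that, as long as $n>0$ somewhere on some $\Sigma_i$, serve that tile. No particle enters $B_i$ except during its own services, and the corridor is empty between services. So if the procedure ends, its heights are stable for $\eta$.

Stop after at most $k$ services. Let $\mathsf s$ be the expected number of services, and $\mathsf a$ the expected number of approaches. Let $\mathsf j_1$ and $\mathsf j_2$ be the expected numbers of jumps in parts (1) and (2). All four are finite. We claim that
\begin{equation}\label{eq:four}
\mathsf j_2\le\delta\ell^{d+2}\mathsf s,\qquad
\mathsf a\le\frac{C_\eps}{\ell^2}(\mathsf j_1+\mathsf j_2),\qquad
\mathsf s\le|V|+\frac{\mathsf s}2+\frac{\mathsf a}{\mu\ell^d},\qquad
\kappa\,\mathsf j_1\le C_\ell|V|+\mathsf j_2 .
\end{equation}

The first inequality follows from \eqref{eq:cheap}.

For the second, label the particles. A particle loses its label on landing in some $\Sigma_j$, and a forced jump from $\Sigma_j$ creates a new label. Each labelled particle performs a simple random walk. Cut its path whenever it has moved Euclidean distance $\ell'/(2\sqrt d)$ from the previous cut. Every approach is preceded by a cut of its own. The sum of the squared displacements of all pieces, minus the total number of jumps, is a martingale. This gives the bound.

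For the third, consider the end of part (1) of a service of tile $i$. At that moment $n\le-D$ on $\Sigma_i$, and there is no labelled particle within distance $2\ell'$ of $\Sigma_i$. Until the next service of $i$, every arrival at $\Sigma_i$ is therefore the end of an approach. So a further service of $i$ requires either more than $\mu\ell^d$ approaches, or an event of conditional probability at most $1/2$.

For the fourth, let $f=n-b+\kappa$ and $\cE=\frac12\sum_xf(x)G_Vf(x)\ge0$. A jump from $x$ to $y$ changes $\cE$ by $G_Vf(y)-G_Vf(x)+R(x,y)/2$. Here $R$ is the effective resistance for conductances $1/2d$, with the complement of $V$ wired. It is at most the resistance between neighbours in $\Z^d$, which equals $2$. So a jump from $x$ changes $\cE$ on average by at most $1-f(x)$. This is at most $-\kappa$ in part (1), and at most $1$ in part (2). Initially $f$ sums to zero on every tile, so it is the divergence of a bounded flow, and $\cE\le C_\ell|V|$ by Thomson's principle. This proves \eqref{eq:four}.

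Together the four inequalities give $\mathsf s\le C_{\eps,\ell}|V|+C_\eps\delta\,\mathsf s$. Choose $\delta$ with $C_\eps\delta\le1/2$, and let $k\to\infty$. The procedure ends almost surely, after $O(|V|)$ jumps on average. By the least action principle, the same bound holds for the stabilisation of $\eta$ in $V$. By monotonicity in $V$ and periodicity, the odometer of $\eta$ on $\Z^d$ has finite mean at every site. A uniformly shifted copy of $\eta$ is thus an ergodic configuration that fixates. The theorem of \cite{RSZ} gives $r-C\eps\le\bar b-\kappa\le\rho_c$.
\end{proof}

\subsection{Stable cubes}

From now on heights are raised in \emph{steps}. A step at $x$ raises $h(x)$ to its next mark or by one, whichever comes first.

Let $B$ be a cube of side $L$, and let $B^{(j)}$ be the concentric cube of side $3^jL$. Put $B^*=B^{(4d+1)}$. Let $\eta$ be a configuration on $B$ with $0\le\eta\le2$. Given constants $\eps,K_0,K_1$, we call a height function $w$ on $\bar B^*$ \emph{bad} if
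\begin{equation}\label{eq:bounded}
|\cF w|\le2\ \text{ in }B^*,\qquad\sum_{\bar B^*}w\le K_0L^{d+2},
\end{equation}
and at least one of the following holds.
\begin{enumerate}
\item[(B1)] $\sum_Bw\ge K_1L^{d+2}$, and some $x\in B$ has no mark in $(0,w(x)]$.
\item[(B2)] $0\le\eta+\cF w\le\cZ w$ in $B$, and $\sum_B(\eta+\cF w)\ge(\rho_c+\eps)L^d$.
\end{enumerate}
Let $\delta_L$ be the supremum, over $\eta$ and over explorations made of steps, of the probability of reaching a bad height function.

\begin{lemma}\label{lem:bad}
There is $K_1=K_1(d)$ such that $\delta_L\to0$ for all $\eps>0$ and $K_0\ge1$.
\end{lemma}

\begin{proof}
Work on the event of Lemma~\ref{lem:noise} for all the cubes $B^{(j)}$, and let $w$ satisfy \eqref{eq:bounded}. Put $m_j=\max_{\bar B^{(j)}}w$. By \eqref{eq:decomp}, $w$ differs in $B^{(j)}$ from a non-negative harmonic function by at most $C(L^2+L^{-1/4}m_j)$. The Harnack inequality gives
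\[
m_{j-1}\le C(K_0L^2+L^{-1/4}m_j).
\]
Starting from $m_{4d+1}\le K_0L^{d+2}$, we obtain $m_1\le CK_0L^2$. The Harnack inequality in $B^{(1)}$ then gives, for large $L$,
\[
\min_Bw\ge cL^{-d}\sum_Bw-CL^2,
\]
with $c$ and $C$ depending only on $d$. If $K_1$ is large, (B1) therefore requires a site of $B$ with no mark in $(0,L^2]$. This has probability at most $L^de^{-L^2}$.

Suppose that, along a sequence of values of $L$, some explorations reach \eqref{eq:bounded} and (B2) with probability at least $p_1>0$. Let $w$ be the height function at which they first do so. As in Section~\ref{ssec:heights}, plant $\eta$ in $B$ below the marks of the exploration, and let $H=h^0+w$. Except on an event of vanishing probability, $0\le\cF H\le\cZ H$ in $B$ and $\|H\|\le CK_0L^2$.

By \eqref{eq:decomp}, the conditional law of the rescaled function $L^{-2}H$ converges along a subsequence, locally uniformly in $Q$. The limit $\psi$ satisfies $\psi\ge1$, $0\le\Delta\psi\le1$ and $\int_Q\Delta\psi\ge\rho_c+\eps$. So the support of the law of $\Delta\psi$ at a uniform point contains some $r\in[\rho_c+\eps,1]$.

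Now run the proof of the first assertion of Lemma~\ref{lem:cell}, with $\Psi(x,t)=\psi(x)$ and $g=v=0$. The conditioning only replaces $p_0$ by $p_0p_1$. Since $H$ is a constant solution of \eqref{eq:flow}, the comparison in Step~3 holds for all times. We conclude that $r$ satisfies the hypothesis of Lemma~\ref{lem:fix}. This contradicts $r>\rho_c$.
\end{proof}

\subsection{Encoding the last stages}

\begin{proof}[Proof of Proposition~\ref{prop:ld}]
We bound the probability that $X_N\ge(\rho_c+4\eps)N^d$. We will choose a large integer $K=K(\eps,d)$, then a large odd $L$, and then let $N\to\infty$. In this proof $c$ and $C$ depend only on $d$.

By the Abelian property we may stabilise $V_N$ in steps, always choosing a doubly occupied site if there is one. Then $0\le n\le2$ in $V_N$ throughout. Particles that leave $V_N$ are kept where they land. Let $u_k$ and $n_k$ be the heights and the configuration after $k$ steps, and let $T$ be the number of steps. The sum $\sum_xu_T(x)$ is dominated by a sum of $N^d$ independent exit times. So it is at most $N^{d+3}$, except with probability $e^{-N^d}$, and we assume this bound.

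Let $B_i$ be the cube of side $L$ centred at $Li$. Let $I$ be the set of $i\in\Z^d$ with $B_i^*\subset V_N$, and let $m=|I|\sim(N/L)^d$.

\textit{Clocks.} Define
\[
\psi_i(x)=(1+|x/L-i|^2)^{-3d},\qquad\omega_i(x)=(1+|x/L-i|^2)^{-3d-1}.
\]
The Laplacian of $(1+|x|^2)^{-3d}$ is a positive multiple of $((5d+2)|x|^2-d)(1+|x|^2)^{-3d-2}$. Hence, for large $L$,
\begin{equation}\label{eq:psi}
L^2\Delta\psi_i\ge c\,\omega_i-C\one_{B_i}.
\end{equation}
The \emph{clock} of $i$ is $\Theta_i(k)=L^{-d-2}\sum_x\omega_i(x)u_k(x)$. Since $\omega_i\le C(1+|i-j|)^{6d+2}\omega_j$, the increments of $\Theta_i$ and $\Theta_j$ over any interval obey the same inequality. Let $k_i=(\lfloor\Theta_i(T)\rfloor-K)_+$, and let $\sigma_i$ be the first step at which $\Theta_i\ge k_i$. Then
\begin{equation}\label{eq:clock}
\Theta_i(T)-\Theta_i(\sigma_i)\le K+1,\qquad\text{and}\qquad\Theta_i(T)-\Theta_i(\sigma_i)\ge K-1\ \text{ if }\sigma_i>0 .
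\end{equation}

\textit{Codes.} Order $I$ by the times $\sigma_i$, breaking ties by a fixed rule. Call the first index the root. For any other $i$, let its parent $i'$ be a nearest earlier index, and put
\[
R_i=|i-i'|,\qquad l_i=k_i-\lfloor\Theta_i(\sigma_{i'})\rfloor .
\]
By \eqref{eq:clock} for $i'$ and the comparison of clocks, $0\le l_i\le CK(1+R_i)^{6d+2}$. The indices with $R_i\ge R$ are at mutual distance at least $R$, so there are at most $Cm/R^d$ of them. Therefore $\sum_i\log(1+R_i)\le Cm$.

A \emph{code} consists of a root with a value $k_i\le N^{d+3}$, a tree of parents, and labels $l_i$, subject to these bounds. For every code, $\prod_i(1+R_i)^{-7d-3}\ge e^{-Cm}$. So the number of codes is at most
\begin{equation}\label{eq:codes}
N^{2d+4}e^{Cm}\Big(\sum_{z\in\Z^d}CK(1+|z|)^{-d-1}\Big)^m\le N^{2d+4}(CK)^m .
\end{equation}
A fixed code defines stopping times $\hat\sigma_i$ recursively. For the root, $\hat\sigma_i$ is the first step at which $\Theta_i\ge k_i$. For any other $i$, it is the first step from $\hat\sigma_{i'}$ onwards at which $\Theta_i\ge\lfloor\Theta_i(\hat\sigma_{i'})\rfloor+l_i$. If there is no such step, we put $\hat\sigma_i=T$. For the true code, $\hat\sigma_i=\sigma_i$ for all $i$.

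\textit{Estimates for a fixed code.} Let $w_i=u_T-u_{\hat\sigma_i}$. Call $i$ \emph{bad} if $w_i$ is bad for the cube $B_i$, the configuration $n_{\hat\sigma_i}$ and the marks above $u_{\hat\sigma_i}$. Here we take $K_0=C(K+1)$, so that the first bound in \eqref{eq:clock} implies \eqref{eq:bounded}. If the sets $\bar B_i^*$, $i\in I'$, are disjoint, then
\begin{equation}\label{eq:allbad}
\P[\text{all }i\in I'\text{ are bad}]\le\delta_L^{|I'|}.
\end{equation}
To see this, let $Z_i(k)=\delta_L$ for $k<\hat\sigma_i$. For $k\ge\hat\sigma_i$, let $Z_i(k)$ be the largest probability of reaching a bad height function by further steps in $\bar B_i^*$, given $n_{\hat\sigma_i}$ and what has been explored there since $\hat\sigma_i$. Each $Z_i$ is a supermartingale, and $Z_i(\hat\sigma_i)\le\delta_L$. Apart from these initial decreases, a step changes at most one of the $Z_i$. So their product is a supermartingale. It ends at one if all $i\in I'$ are bad.

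Call $i$ \emph{noisy} if $\Theta_i(T)-\Theta_i(\hat\sigma_i)\le K+1$ and
\[
M_i:=\sum_{x\in\Z^d}\psi_i(x)\big(\Delta w_i(x)-n_T(x)+n_{\hat\sigma_i}(x)\big)\ge L^d .
\]
The sum $\sum_{i\in I'}M_i$ is the final value of a compensated sum of jumps. We have $|\psi_i(y)-\psi_i(x)|\le C\psi_i(x)/L$ for $y\sim x$. Also $\sum_i\psi_i^{1/2}\le C$ and $\psi_i^{3/2}\le\omega_i$. By the Cauchy--Schwarz inequality, a jump from $x$ after step $k$ has squared size at most $CL^{-2}\sum_{i\in I'}\omega_i(x)\one\{\hat\sigma_i\le k\}$. If all $i\in I'$ are noisy, the predictable quadratic variation is therefore at most $CKL^d|I'|$. The exponential martingale with parameter $c/K$ gives
\begin{equation}\label{eq:allnoisy}
\P[\text{all }i\in I'\text{ are noisy}]\le\exp(-cL^d|I'|/K).
\end{equation}

\textit{Conclusion.} Now use the true code. Since $\sum_i\psi_i\le C$ and there are $N^d$ particles, all but $\eps m$ indices satisfy $\sum_x\psi_i(x)n_T(x)\le CL^d/\eps$. Let $i$ be such an index, and suppose that it is not noisy. If $\sigma_i>0$, then \eqref{eq:psi} and \eqref{eq:clock} give
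\[
c(K-1)L^{d+2}-C\sum_{B_i}w_i\le L^2\sum_x\psi_i(x)\Delta w_i(x)\le(C/\eps+1)L^{d+2}.
\]
We fix $K$ so large that this implies $\sum_{B_i}w_i\ge K_1L^{d+2}$.

Suppose in addition that $B_i$ ends with at least $(\rho_c+\eps)L^d$ particles. Then $i$ is bad. Indeed, if $\sigma_i=0$, or if every site of $B_i$ has met a mark since $\sigma_i$, then (B2) holds because the final configuration is stable. In the remaining case (B1) holds.

If $X_N\ge(\rho_c+4\eps)N^d$ and $N$ is large, at least $2\eps m$ of the cubes $B_i$ end with this many particles. So at least $\eps m$ indices are bad or noisy. Hence there is a set $I'$ of at least $c\eps m$ indices, with disjoint $\bar B_i^*$, which are all bad or all noisy. Summing over codes and over $I'$, and using \eqref{eq:codes}, \eqref{eq:allbad} and \eqref{eq:allnoisy}, we obtain
\[
\P\big[X_N\ge(\rho_c+4\eps)N^d\big]\le e^{-N^d}+N^{2d+4}(CK)^m\big(\delta_L+e^{-cL^d/K}\big)^{c\eps m}.
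\]
The constant $K$ does not depend on $L$. By Lemma~\ref{lem:bad}, we can fix $L$ so that the last term is at most $N^{2d+4}e^{-m}$. Since $m\sim(N/L)^d$, the proposition follows.
\end{proof}

\end{document}
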